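\documentclass[10pt]{amsart}
\usepackage{lmodern}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\Ab}{\operatorname{Ab}}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\term}[1]{\textbf{\textit{#1}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Presymplectic slices and Abreu's equation on convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

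\begin{abstract}
We prove that Abreu's equation, with the natural boundary condition
given by a boundary measure, is solvable on a convex body of any
dimension if and only if Donaldson's stability condition holds. The
body is arbitrary, and the density of the measure need only lie between
two positive constants. This covers the smooth domains proposed by
Donaldson \cite{Do05}, as well as non-simple polytopes, and gives
extremal metrics on stable toric varieties with arbitrary
singularities. The proof approximates the body by simple polytopes with
real labels, realized as presymplectic slices in the sense of Ratiu and
Zung \cite{RZ}, and rests on estimates which do not depend on the number
of facets.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

By the work of Guillemin \cite{Gu} and Abreu \cite{Ab}, an invariant
K\"ahler metric on a compact toric manifold is encoded by a convex
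function $u$ on the momentum polytope, and it has scalar curvature $A$
exactly when $u$ satisfies \textit{Abreu's equation}
\begin{equation}\label{eq:Abreu}
\Ab(u):=-\sum_{i,j}\frac{\partial^2u^{ij}}{\partial x_i\partial x_j}=A,
\qquad (u^{ij})=(D^2u)^{-1}.
\end{equation}

Donaldson \cite{Do02,Do05} observed that the problem makes sense without
a manifold. Given a bounded convex domain $\Omega\subset\R^n$ and a
measure $\sigma$ on its boundary, equation \eqref{eq:Abreu} and its
boundary condition arise from minimizing the \textit{Mabuchi functional}
\begin{equation}\label{eq:functionals}
\cF(u)=-\int_\Omega\log\det D^2u\,dx+\cL(u),\qquad
\cL(u)=\int_{\partial\Omega}u\,d\sigma-\int_\Omega Au\,dx.
\end{equation}
In \cite{Do05} he posed this problem in two settings: simple polytopes,
and smooth strictly convex domains. He proposed that it is governed by
\textit{stability}, that is, by the positivity of $\cL$ on convex
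functions. He also expected minimizers to behave like
$s^{-1}\delta\log\delta$ at the boundary, where $s$ is the density of
$\sigma$ and $\delta$ is the distance to $\partial\Omega$.

We solve the existence problem for all convex bodies. In outline, we
prove the following.

$\bullet$ (Theorem \ref{thm:main}) \textit{Let $\Omega$ be any bounded
convex domain, let $s$ lie between two positive constants, and let $A$
be bounded. Then Abreu's equation with its natural boundary condition is
solvable if and only if stability holds. Up to affine functions, the
solution is unique and is the only minimizer of $\cF$. It is continuous
up to the boundary, and smooth in $\Omega$ if $A$ is.}

$\bullet$ (Theorem \ref{thm:polytope} and Theorem \ref{thm:curved})
\textit{On a polytope, simple or not, with $A$ smooth and $s$ constant
on facets, the solution satisfies Guillemin's boundary condition along
every simple face. On a strictly convex $C^1$ domain with $s$
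continuous, it has the expected leading term $s^{-1}\delta\log\delta$ at
almost every boundary point.}

Earlier existence results concern mostly simple polytopes. Polygons were
treated by Donaldson \cite{Do09} and Chen--Li--Sheng \cite{CLS18}, and
the necessity of stability was shown in \cite{CLS14}. In all dimensions,
Zhou and Zhu \cite{ZZ} constructed weak minimizers, and
Chen--Han--Li--Sheng \cite{CHLS} proved interior estimates on a fixed
polytope. The Delzant case follows from the estimates of Chen and Cheng
\cite{CC}; see \cite{He,LLS,NS}. Legendre \cite{Leg} states the
resulting criterion, with $A$ affine, for all simple labelled polytopes,
so we regard the simple case as essentially known. Beyond it, Berman and
Berndtsson \cite{BB} solved the K\"ahler--Einstein equation on any
convex body. This corresponds to one particular $\sigma$, for which the
problem is of second order. Pan and T\^o \cite{PT} obtained singular
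extremal metrics on log terminal varieties with a suitable resolution
and coercive Mabuchi energy. We know of no earlier proof that stability
implies existence on a curved domain, even in the plane, or on a general
non-simple polytope.

Our starting point is an idea of Ratiu and Zung \cite{RZ}, who build on
a construction of Prato \cite{Pr}. A simple polytope, however
irrational, lifts to a transversal slice of a regular polyhedral set in
higher dimension, and over this slice lies a compact presymplectic toric
manifold. For a Delzant polytope the lattice dictates the boundary
measure, but for a slice the density on each facet can be prescribed
freely. Slices therefore approximate every pair $(\Omega,\sigma)$, and
each of them comes with a closed manifold on which the continuity method
can be set up. A non-simple polytope is a non-transversal slice, and we
reach it by translating the slicing subspace.

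The main difficulty is the passage to the limit, in which the number of
facets, and with it the dimension of the manifold, is unbounded. The new
ingredient is a set of estimates \textit{up to the boundary} which are
independent of the combinatorics (Propositions \ref{prop:decay} and
\ref{prop:twosided}). They show that the Monge--Amp\`ere density of the
Legendre transform decays at a uniform exponential rate, and this is
what preserves the boundary condition in the limit.

Section \ref{sec:statements} contains the definitions and precise
statements. Section \ref{sec:slices} describes the slices and their
transverse K\"ahler geometry. The estimates occupy Section
\ref{sec:estimates}, and the theorems are proved in Section
\ref{sec:proofs}. Section \ref{sec:remarks} comments on related work and
on what remains open.

\section{The existence theorem}\label{sec:statements}

\subsection{The stability condition} \hfill

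A \term{datum} is a triple $(\Omega,\sigma,A)$, where
$\Omega\subset\R^n$ is bounded, open and convex, $A\in L^\infty(\Omega)$,
and $\sigma$ is a measure on $\partial\Omega$ whose density $s$ with
respect to surface measure lies between two positive constants. We place
the origin in $\Omega$, write
$\delta(x)=\operatorname{dist}(x,\partial\Omega)$, and sum over repeated
upper and lower indices.

A convex function $v$ on $\Omega$ has boundary values
$v(y)=\lim_{t\uparrow1}v(ty)\in(-\infty,\infty]$. Let $\cC$ be the set
of convex functions whose boundary values are $\sigma$-integrable. We
call $v$ \term{normalized} if $v\geq v(0)=0$. For such $v$ and
$0\leq t<1$,
\begin{equation}\label{eq:elementary}
\int_{\Omega\setminus t\Omega}v\,dx\leq C(1-t)\int_{\partial\Omega}v\,d\sigma,
\qquad
\int_\Omega|\nabla v|\,dx\leq C\int_{\partial\Omega}v\,d\sigma,
\end{equation}
where $C$ depends only on $n$, $\operatorname{diam}\Omega$ and $\inf s$.
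The first inequality holds because $v$ increases along rays. The second
holds because the variation of $v$ along a chord is at most the sum of
its two end values.

Thus $\cL$ is finite on $\cC$. We define $\cF$ on $\cC$ using the almost
everywhere Hessian. It takes values in $(-\infty,\infty]$, since
$\int\delta\,\Delta v\leq\int|\nabla v|$ and $\log\delta$ is integrable.

\begin{definition}
A datum is \term{stable} if $\cL$ vanishes on affine functions and
$\cL(v)>0$ for every non-affine $v\in\cC$.
\end{definition}

By Proposition \ref{prop:uniform} below, this is equivalent to the
uniform inequality which is Condition 1 in \cite{Do05}.

\begin{definition}\label{def:solution}
A \term{solution} for the datum $(\Omega,\sigma,A)$ is a function
$u\in C(\overline\Omega)\cap C^2(\Omega)$, with $D^2u>0$ and
$u^{ij}\in L^1(\Omega)$, such that
\begin{equation}\label{eq:weak}
\int_\Omega u^{ij}\phi_{ij}\,dx=\cL(\phi)
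\end{equation}
holds for all $\phi\in C^\infty(\R^n)$ and for $\phi=u$.
\end{definition}

This is the Euler--Lagrange condition for $\cF$. Test functions
supported in $\Omega$ give \eqref{eq:Abreu}. The others express the
natural boundary conditions $u^{ij}\bn_j=0$ and
$-(\partial_iu^{ij})\bn_j=s$, where $\bn$ is the outer unit normal. The
choice $\phi=u$ reads $\cL(u)=n|\Omega|$. In both of Donaldson's
settings, a solution in his sense satisfies \eqref{eq:weak}, by
\cite[Corollary 1]{Do05}.

\begin{example}{\rm
Let $\Omega$ have barycenter $0$, and take $s(y)=y\cdot\bn(y)$ and
$A=n$. Then $\cL(v)=\int_\Omega x\cdot\nabla v$. This vanishes for
affine $v$ and is at least $\int_\Omega v$ for normalized $v$, so the
datum is stable. It is the K\"ahler--Einstein datum of \cite{BB}. By
Proposition \ref{prop:uniform}, every density uniformly close to this
one also gives a stable datum, with a suitable affine function $A$.
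}\end{example}

\subsection{Statement of the results} \hfill

\begin{theorem}\label{thm:main}
For a datum $(\Omega,\sigma,A)$ the following are equivalent:
\begin{itemize}
\item[{\rm (i)}] it is stable;
\item[{\rm (ii)}] it has a solution;
\item[{\rm (iii)}] $\cF$ attains a finite minimum over $\cC$ at a
function $u\in C^2(\Omega)$ with $D^2u>0$.
\end{itemize}
In that case the solution $u$ is unique up to affine functions, and the
minimizers of $\cF$ on $\cC$ are exactly the solutions. Moreover
$u\in C^{3,\alpha}_{\rm loc}(\Omega)$ for all $\alpha<1$, $u$ is smooth
on any open subset of $\Omega$ where $A$ is smooth, $\nabla u$ is a
diffeomorphism onto $\R^n$, and
\begin{equation}\label{eq:gradient}
C^{-1}|\log\delta|-C\leq|\nabla u|\leq C|\log\delta|+C .
\end{equation}
\end{theorem}

A \term{labelled polytope} is a compact $n$-dimensional polytope
$P=\{\ell_1\geq0,\dots,\ell_d\geq0\}$ together with one defining affine
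function $\ell_a$ for each facet. Put
\[
\nu_a=\nabla\ell_a,\qquad s_a=1/|\nu_a|,\qquad \bn_a=-s_a\nu_a,
\]
and let $\sigma$ have density $s_a$ on the $a$-th facet. Every positive
density which is constant on facets arises in this way.

A point $y\in P$ is \term{simple} if the $\nu_a$ with $\ell_a(y)=0$ are
linearly independent; we then number these facets $1,\dots,m$. A convex
function $u$ satisfies \term{Guillemin's condition} at such a point if
\[
u-\sum_{a\leq m}\ell_a\log\ell_a\qquad\text{and}\qquad
\ell_1\cdots\ell_m\det D^2u
\]
extend smoothly to a neighborhood of $y$, and the second extension is
positive. On a face, this positivity says that the restriction of $u$
has positive definite Hessian. If $P$ is simple, we write $\cS(P)$ for
the set of convex functions satisfying the condition at every point of
$P$. This is the class of \cite[Definition 1]{Do05}.

\begin{theorem}\label{thm:polytope}
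Let $P$ be any labelled polytope and $A\in C^\infty(P)$. If the datum is
stable, its solution satisfies Guillemin's condition at every simple
point of $P$.
\end{theorem}

\begin{corollary}\label{cor:toric}
Let $(X,L)$ be a polarized normal toric variety, not necessarily
$\mathbb{Q}$-Gorenstein. Label its polytope by the primitive normals,
and let $A$ be the affine function for which $\cL$ vanishes on affine
functions. If this datum is stable, then $c_1(L)$ contains an invariant
closed positive current with bounded local potentials which is a smooth
extremal K\"ahler metric on the regular locus of $X$.
\end{corollary}

By \cite{NS}, the hypothesis of the corollary is uniform relative
K-polystability with respect to toric test configurations.

\begin{theorem}\label{thm:curved}
Suppose that $\partial\Omega$ is $C^1$ and contains no segment, that $s$
is continuous, and that the datum is stable. Then the solution satisfies
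\begin{equation}\label{eq:ratio}
\lim_{x\to y}\frac{\log\det D^2u(x)}{|\nabla u(x)|}=s(y)
\qquad\text{for every }y\in\partial\Omega .
\end{equation}
For almost every $y\in\partial\Omega$, as $x\to y$ along the segment
$[0,y]$,
\begin{equation}\label{eq:dlogd}
u(x)=u(y)+\big(s(y)^{-1}+o(1)\big)\,\delta(x)\log\delta(x).
\end{equation}
\end{theorem}

\subsection{Necessity and persistence of stability} \hfill

The next two propositions extend to convex bodies arguments which are
familiar for a fixed polytope \cite{Do02,CLS14}.

\begin{proposition}\label{prop:necessity}
Let $H$ be a continuous field of positive definite matrices on $\Omega$
such that $\int_\Omega H^{ij}\phi_{ij}\leq\cL(\phi)$ for every $\phi$
which is smooth and convex near $\overline\Omega$. Then
\begin{equation}\label{eq:Fatou}
\int_\Omega H^{ij}\,dv_{ij}\leq\cL(v)\qquad\text{for all }v\in\cC,
\end{equation}
where $(dv_{ij})$ is the Hessian measure of $v$, and the datum is
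stable.
\end{proposition}

\begin{proof}
Applying the hypothesis to $\pm\phi$ with $\phi$ affine gives
$\cL(\phi)=0$. So we may assume that $v$ is normalized. For $t<1$ the
function $v(tx)$ is convex near $\overline\Omega$, and it increases to
$v$ as $t\uparrow1$. Mollifying these functions, we obtain smooth convex
$\phi_k\to v$, locally uniformly in $\Omega$, with
$\cL(\phi_k)\to\cL(v)$. Their Hessians converge weakly as measures.
Hence $\int\eta H^{ij}dv_{ij}\leq\cL(v)$ for all $\eta\in C_c(\Omega)$
with $0\leq\eta\leq1$, which proves \eqref{eq:Fatou}. The left side of
\eqref{eq:Fatou} is positive unless $v$ is affine.
\end{proof}

We say that data $(\Omega_k,\sigma_k,A_k)$ \term{converge} to
$(\Omega,\sigma,A)$ if $\overline\Omega_k\to\overline\Omega$ in the
Hausdorff metric, $\sigma_k\to\sigma$ weakly as measures on $\R^n$,
$A_k1_{\Omega_k}\to A1_\Omega$ in $L^1$, and $s_k$, $1/s_k$, $|A_k|$ are
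uniformly bounded.

\begin{proposition}\label{prop:uniform}
If a sequence of data converges to a stable datum, there is $\lambda>0$
such that, for all large $k$ and all normalized $v\in\cC(\Omega_k)$,
\[
\cL_k(v)\geq\lambda\int_{\partial\Omega_k}v\,d\sigma_k .
\]
In particular, every stable datum satisfies such an inequality.
\end{proposition}

\begin{proof}
Otherwise, along a subsequence, there are normalized $v_k$ with
$\int v_k\,d\sigma_k=1$ and $\limsup\cL_k(v_k)\leq0$. By
\eqref{eq:elementary} they are bounded in $L^1$, so a subsequence
converges locally uniformly in $\Omega$ to a normalized convex function
$v$. The first inequality in \eqref{eq:elementary} also shows that no
mass escapes to the boundary. Thus
$\int Av=\lim\int A_kv_k\geq1$, and $v\neq0$. For $t<1$,
\[
\int v(ty)\,d\sigma(y)=\lim_k\int v_k(ty)\,d\sigma_k(y)\leq1 .
\]
Hence $v\in\cC$ and $\cL(v)\leq0$, contradicting stability.
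\end{proof}

\section{Presymplectic slices}\label{sec:slices}

\subsection{Normal form near a simple point} \hfill

For a smooth convex function $u$ with $D^2u>0$ we use the notation
\[
\xi=\nabla u(x),\quad f(\xi)=x\cdot\xi-u(x),\quad G=\log\det D^2f,\quad
w(x)=e^{G(\xi)} .
\]
Then $f_{ij}=u^{ij}$ and $\partial_iu^{ij}=\partial G/\partial\xi_j$.
Differentiating once more gives the standard formulas
\begin{equation}\label{eq:forms}
\Ab(u)=-f^{ij}G_{ij}=-w^{-1}u^{ij}w_{ij},
\end{equation}
where $f,G$ are differentiated in $\xi$ and $u,w$ in $x$. We write
$h(\xi)=\max_{x\in P}x\cdot\xi$ for the support function of $P$.

Let $y$ be a simple point of a labelled polytope $P$. Linear coordinates
are \term{adapted} to $y$ if $\ell_a=x_a-y_a$ for $a\leq m$. In such
coordinates put
\[
U_y=\C^m\times(\C^*)^{n-m},\qquad \tau_j=|\zeta_j|^2=e^{\xi_j},\qquad
\psi_y(\zeta)=f(\xi)-y\cdot\xi .
\]
So far $\psi_y$ is defined only on $(\C^*)^n\subset U_y$. There,
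\eqref{eq:forms} says that $\Ab(u)$ is the scalar curvature of
$\ddb\psi_y$. The function
\[
\rho=\sum_{a\leq m}\max(\xi_a,0)+\sum_{j>m}|\xi_j|
\]
is an exhaustion of $U_y$. Since $P-y$ lies between two boxes of the
form $[0,r]^m\times[-r,r]^{n-m}$, we have
\begin{equation}\label{eq:box}
c\rho\leq h_y:=h-y\cdot\xi\leq C\rho .
\end{equation}
The following is a local form of the Guillemin--Abreu correspondence.

\begin{proposition}\label{prop:dictionary}
{\rm (i)} If $P$ is simple and $u\in\cS(P)$, then $\nabla u$ maps
$\operatorname{int}P$ onto $\R^n$, and each $\psi_y$ extends to a smooth
strictly plurisubharmonic function on $U_y$.

{\rm (ii)} Let $y$ be a simple point of any labelled polytope. Let $f$
be smooth on $\R^n$, with $D^2f>0$ and $f-h$ bounded. If $\psi_y$ extends
to a smooth strictly plurisubharmonic function on $U_y$, then the
Legendre transform $u$ of $f$ satisfies Guillemin's condition at $y$.
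\end{proposition}

\begin{proof}
(i) Let $P_y$ be $P$ minus the facets which do not contain $y$. The map
\[
\tau=(e^{\partial_1u},\dots,e^{\partial_nu}):
P_y\to[0,\infty)^m\times(0,\infty)^{n-m}
\]
is smooth, and $\tau_a/\ell_a$ is smooth and positive for $a\leq m$. Its
Jacobian $J=\tau_1\cdots\tau_n\det D^2u$ is positive, so it is a local
diffeomorphism of manifolds with corners. Moreover
\begin{equation}\label{eq:proper}
\psi_y=(x-y)\cdot\nabla u-u=-\sum_{b>m}\ell_b(y)\log\ell_b(x)+O(1),
\end{equation}
while $\psi_y\leq C\rho+O(1)$. Hence $\tau$ is proper. It is therefore a
covering of a simply connected space, and so a diffeomorphism. The
function $(x-y)\cdot\nabla u-u$ is smooth on $P_y$, so $\psi_y$ is a
smooth function of $\tau$, and thus of $\zeta$. Its complex Hessian is
positive on a dense set and has determinant $1/J$, so it is positive
everywhere.

(ii) By \cite{Schw}, $\psi_y=\Psi(\tau)$ with $\Psi$ smooth. Then
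$x_j-y_j=\tau_j\partial_j\Psi$, and the Jacobian of $\tau\mapsto x$ is
$\det(\partial_j\bar\partial_k\psi_y)>0$. For $a\leq m$, the function
$\tau_a\partial_a\Psi$ vanishes at $\tau_a=0$ and has
$\tau_a$-derivative $\partial_a\bar\partial_a\psi_y>0$; hence
$\partial_a\Psi>0$. By \eqref{eq:box}, $\psi_y$ attains a minimum on
$U_y$, and there $x=y$. So $\tau$ is a smooth function of $x$ near $y$,
with $\tau_a=\ell_a/\partial_a\Psi$ for $a\leq m$. The claim follows from
\[
u=\sum_j(x_j-y_j)\log\tau_j-\Psi,\qquad
\tau_1\cdots\tau_n\det D^2u=1/\det(\partial_j\bar\partial_k\psi_y).
\qedhere
\]
\end{proof}

For simple $P$, let $\kappa$ be the function on $\R^n$ which is linear on
each cone of the normal fan and satisfies $\kappa(\bn_a)=s_a$.

\begin{proposition}\label{prop:classical}
Let $P$ be simple and $u\in\cS(P)$. Then $\Ab(u)\in C^\infty(P)$, and
$u$ is a solution for $A=\Ab(u)$ in the sense of Definition
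\ref{def:solution}. The functions $f-h$ and $G+\kappa$ are bounded on
$\R^n$.
\end{proposition}

\begin{proof}
In adapted coordinates,
$u^{jk}=\delta_{jk}(x_j-y_j)+\tau_j\tau_k\,\partial_j\partial_k\Psi$. So
$u^{jk}$ is smooth on $P$, and on the $a$-th facet
\[
u^{jk}\nu_{a,k}=0,\qquad(\partial_ju^{jk})\nu_{a,k}=1.
\]
Two integrations by parts give \eqref{eq:weak} for smooth $\phi$, as in
\cite{Do02}. Apply it to
$(\ell_a+\varepsilon)\log(\ell_a+\varepsilon)$ and let
$\varepsilon\to0$, using $u^{jk}\nu_{a,j}\nu_{a,k}=O(\ell_a)$. This gives
\eqref{eq:weak} for $\ell_a\log\ell_a$, and hence for $u$.

The function $f-h$ is bounded because $u$ is. In coordinates adapted to
a vertex $y$, the normal cone of $y$ is $\{\xi_j\leq0\text{ for all }j\}$.
On it, $G+\kappa=G-\sum\xi_j=\log\det(\partial_j\bar\partial_k\psi_y)$,
which is bounded on the closed unit polydisc. A linear change of
coordinates changes $G$ only by a constant.
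\end{proof}

\subsection{Lifting of a labelled polytope} \hfill

Let $P$ be simple. The map $\ell=(\ell_1,\dots,\ell_d)$ lifts $P$ to the
slice $\ell(\R^n)\cap[0,\infty)^d$ of the momentum image of $\C^d$.
Simplicity says that this slice is transversal. As in \cite{RZ}, its
preimage
\[
M=\{z\in\C^d\mid (|z_1|^2,\dots,|z_d|^2)=\ell(x)\text{ for some }x\in P\}
\]
is a closed manifold of dimension $n+d$, invariant under
$\mathbb{T}^d$. The restriction $\omega$ of
$i\sum dz_a\wedge d\bar z_a$ has constant rank $2n$. Its kernel is framed
by the vector fields $Y_1,\dots,Y_{d-n}$ which correspond to a basis of
$\{t\in\R^d\mid\sum t_a\nu_a=0\}$. The leaves of the kernel foliation
need not be closed, and we never form their quotient.

The function $u_0=\sum_a(\ell_a\log\ell_a-\ell_a)$ belongs to $\cS(P)$,
by the Cauchy--Binet formula. Let $f_0$ be its Legendre transform. In
coordinates adapted to $y\in P$, consider the local branches of
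\[
\zeta_j=\prod_{b=1}^dz_b^{\nu_{b,j}}\qquad\text{on }
\{z\in M\mid z_b\neq0\text{ for }b>m\}.
\]
They differ by rotations, and $\log|\zeta_j|^2=\partial_ju_0(x)$, so
their images cover $U_y$. The pull-back of $\ddb(f_0-y\cdot\xi)$ is
$\omega$, because both forms equal $\sum dx_j\wedge d\arg\zeta_j$ on a
dense set. Hence the branches are submersions whose fibers are tangent
to $\ker\omega$. The transition maps are monomial, with exponent $0$ or
$1$ in each coordinate that vanishes on the overlap, so they are
holomorphic. The kernel foliation is thus transversely K\"ahler.

Smooth invariant functions on $M$ are the same as functions of $\xi$
which extend smoothly to every $U_y$. By Proposition
\ref{prop:dictionary}, the map $u\mapsto\varphi=f-f_0$ is therefore a
bijection from $\cS(P)$ onto the set of smooth invariant $\varphi$ for
which $\omega_\varphi=\omega+\ddb\varphi$ is transversely positive.

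As in the symplectization theorem of \cite{RZ}, choose invariant
$1$-forms $\alpha_i$ with $\alpha_i(Y_j)=\delta_{ij}$, and put
$\Theta=\alpha_1\wedge\dots\wedge\alpha_{d-n}$. The forms $d\alpha_i$ are
basic, so $\beta\wedge d\Theta=0$ for every basic $(2n-1)$-form $\beta$.
Hence $\int_Md\beta\wedge\Theta=0$, and transverse integration by parts
is valid for the volume form $\omega_\varphi^n\wedge\Theta$. Now add
$\sum\alpha_i^2$ to the transverse metric of $\omega_\varphi$. It follows
that the Laplacian of this Riemannian metric on $M$ acts on invariant
functions as a constant multiple of the transverse Laplacian
$\Delta_\varphi$.

\begin{proposition}\label{prop:open}
Let $P$ be simple, and let $A_t=(1-t)A_0+tA_1$, where
$A_0,A_1\in C^\infty(P)$ are such that the corresponding functionals
$\cL$ vanish on affine functions. Then the set of $t$ for which
$\Ab(u)=A_t$ is solvable in $\cS(P)$ is open.
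\end{proposition}

\begin{proof}
Extend $A_0,A_1$ smoothly to $\R^n$. Consider the map
\[
(\varphi,a,t)\mapsto
\operatorname{Scal}(\omega_\varphi)-(A_t+a)(x_\varphi)
\in C^\alpha(M)^{\mathbb{T}^d},
\]
where $\varphi\in C^{4,\alpha}(M)^{\mathbb{T}^d}$, $a$ is an affine
function, and $x_\varphi=\nabla_\xi(f_0+\varphi)$. At a solution with
$a=0$, its derivative in the first two variables is
\[
(\dot\varphi,\dot a)\mapsto
-\partial_i\partial_j(u^{ik}\dot\varphi_{kl}u^{lj})-\dot a(x_\varphi)
=-\mathcal{D}^*\mathcal{D}\dot\varphi-\dot a(x_\varphi).
\]
Here $\mathcal{D}=\bar\partial\nabla^{1,0}$ is taken transversely, and
$\mathcal{D}^*\mathcal{D}$ is the Lichnerowicz operator
\cite[Chapter 4]{Sz}. It differs from $\Delta_\varphi^2$ by terms of
order at most two. By elliptic theory on the closed manifold $M$, it is
Fredholm of index zero on invariant functions. It is also symmetric, so
its range is the orthogonal complement of its kernel.

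If $\dot\varphi$ is in the kernel, then $\mathcal{D}\dot\varphi=0$. In
the coordinates $\log\zeta_j$, the components of
$\nabla^{1,0}\dot\varphi$ are the real functions
$\partial\dot\varphi/\partial x_j$. Being holomorphic, they are constant.
So the kernel consists of the affine functions of $x_\varphi$, and the
derivative above is onto.

The implicit function theorem and elliptic regularity now give, for
nearby $t$, functions $u_t\in\cS(P)$ with $\Ab(u_t)=A_t+a_t$ and $a_t$
affine. Testing \eqref{eq:weak} with $\phi=a_t$ yields $\int_Pa_t^2=0$.
\end{proof}

\section{A priori estimates}\label{sec:estimates}

Throughout this section $P$ is a simple labelled polytope, $u\in\cS(P)$
is normalized, $A=\Ab(u)$, and $\Lambda\geq1$ is a number such that
\begin{equation}\label{eq:Lambda}
B_{1/\Lambda}\subset P\subset B_\Lambda,\qquad
\Lambda^{-1}\leq s_a\leq\Lambda,\qquad|A|\leq\Lambda,\qquad
\int_{\partial P}u\,d\sigma\leq\Lambda .
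\end{equation}
Note that $0\leq f\leq h$, and that $\kappa(\xi)\geq|\xi|/\Lambda$ by the
triangle inequality. The bounds on $f-h$ and $G+\kappa$ in Proposition
\ref{prop:classical} depend on $u$. We use them only qualitatively, to
see that certain extrema are attained.

\subsection{Estimates independent of the facets} \hfill

In this subsection constants depend only on $n$, $\Lambda$ and the
parameters displayed. The first lemma is Donaldson's barrier estimate
\cite[Theorem 5]{Do05}; we repeat the proof to keep track of the
constant.

\begin{lemma}\label{lem:barrier}
For $0<\beta<1$ we have $w\leq C_\beta\,\delta^\beta$. In particular
$G\leq C$.
\end{lemma}

\begin{proof}
Fix a facet. Let $t$ be the distance to its hyperplane, and $x'$ the
component of $x$ parallel to it. Put $b=t^\beta(C_0-|x'|^2)$. Then
\[
\det(-D^2b)=2^{n-1}t^{n\beta-2}
\big(\beta(1-\beta)(C_0-|x'|^2)-2\beta^2|x'|^2\big).
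\]
For large $C_0=C_0(\beta,\Lambda)$, the function $b$ is positive and
concave in $\operatorname{int}P$, with $\det(-D^2b)\geq t^{n\beta-2}$.
Since $w/\prod\ell_a$ is smooth on $P$, the quotient $w/b$ vanishes on
$\partial P$ and has an interior maximum. At that point
$D^2w/w\leq D^2b/b$, and \eqref{eq:forms} gives
\[
\Lambda b\geq-u^{ij}b_{ij}\geq n\big(w\det(-D^2b)\big)^{1/n}.
\]
So the maximum is at most $Cb^{n-1}t^{2-n\beta}\leq Ct^{2-\beta}\leq C$.
Thus $w\leq Ct^\beta$, and we minimize over the facets.
\end{proof}

\begin{lemma}\label{lem:tails}
Let $v$ be convex on $\operatorname{int}P$, and suppose that
$|\{|\nabla v|\geq t\}|\leq C_1e^{-t/C_1}$ for all $t\geq0$. Then, with
$C$ depending also on $C_1$,
\[
|\nabla v|\leq C(1+|\log\delta|),\qquad
|v(x)-v(x')|\leq Cr(1+|\log r|)\quad(r=|x-x'|).
\]
\end{lemma}

\begin{proof}
Let $\xi\neq0$ be a subgradient at $x$. If $x'-x$ makes an angle at most
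$\pi/3$ with $\xi$, monotonicity gives $|\nabla v(x')|\geq|\xi|/2$. Hence
$c\,\delta(x)^n\leq C_1e^{-|\xi|/2C_1}$, which is the first estimate.

For the second we may assume $r<1$. We have
$\delta((1-t)x)\geq t/\Lambda$ for $x\in P$. Integrate the first estimate
along the broken line through $x$, $(1-r)x$, $(1-r)x'$ and $x'$.
\end{proof}

Let $\mu=e^Gd\xi$, which is the image of Lebesgue measure on $P$ under
$\nabla u$. By \eqref{eq:elementary},
\begin{equation}\label{eq:tight}
\mu\{|\xi|\geq R\}\leq C/R .
\end{equation}
We improve this to exponential decay by an argument of
Alexandrov--Bakelman--Pucci type. The point is that contact sets for the
operator $f^{ij}\partial_i\partial_j$ are measured by $\mu$ itself.

\begin{lemma}\label{lem:contact}
Let $g\in C^2(\R^n)$ satisfy $f^{ij}g_{ij}\leq K$, where $K>0$.

{\rm (i)} For closed $Z\subset\R^n$, the set of $p$ such that
$g(\xi)-p\cdot\xi$ has a global minimum at a point of $Z$ has Lebesgue
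measure at most $(K/n)^n\mu(Z)$.

{\rm (ii)} Suppose that $g-p\cdot\xi$ attains its minimum for every $p$
in a ball of radius $r$. Then for one such $p$ it does so in $B_R$,
where $R=R(n,\Lambda,K,r)$.
\end{lemma}

\begin{proof}
At a minimum point, $p=\nabla g$ and $D^2g\geq0$. The inequality of
arithmetic and geometric means then gives $\det D^2g\leq(K/n)^ne^G$, and
(i) follows from the area formula. For (ii), apply (i) to
$Z=\{|\xi|\geq R\}$ and use \eqref{eq:tight}.
\end{proof}

\begin{proposition}\label{prop:decay}
We have
\[
G(\xi)\leq C-\frac{|\xi|}{4\Lambda}.
\]
Consequently $u$ satisfies the conclusions of Lemma \ref{lem:tails}, and
$h-C\leq f\leq h$.
\end{proposition}

\begin{proof}
The function $g=-G$ satisfies $f^{ij}g_{ij}=A\leq\Lambda$. Fix a unit
vector $e$, and let $p$ range over the ball with center $e/2\Lambda$ and
radius $1/4\Lambda$. Since $g-\kappa$ is bounded and
$|p|\leq3/4\Lambda$, the function $g-p\cdot\xi$ tends to $+\infty$ at
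infinity. By Lemma \ref{lem:contact}, for one such $p$ its minimum is
attained in $B_R$. By Lemma \ref{lem:barrier}, this minimum is at least
$-C$. Thus, for $t\geq0$,
\[
G(te)\leq C-t\,p\cdot e\leq C-t/4\Lambda .
\]
So $\mu$ has exponential tails, and Lemma \ref{lem:tails} applies to
$u$. In particular $0\leq u\leq C$, which gives the bounds on $f$.
\end{proof}

The next result turns any inequality on the normals of $P$ into a global
bound for $G$. Its constants depend also on $K$, $\varepsilon$ and an
upper bound for $|p|$.

\begin{proposition}\label{prop:twosided}
Let $K\geq0$, $\varepsilon>0$ and $p\in\R^n$.

{\rm (i)} If $p\cdot\bn_a\leq Kh(\bn_a)+s_a$ for all $a$, then
$G\leq Kh-p\cdot\xi+C$.

{\rm (ii)} If $p\cdot\bn_a\leq Kh(\bn_a)-s_a-\varepsilon$ for all $a$,
then $G\geq-Kh+p\cdot\xi-C$.

In particular, $G\geq-C(1+|\xi|)$.
\end{proposition}

\begin{proof}
(i) The function $Kh+\kappa-p\cdot\xi$ is linear on the cones of the fan
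and nonnegative on their rays, so it is nonnegative. Therefore
\[
g=(K+1)f-G-p\cdot\xi
\]
is such that $g-h$ is bounded below. Also $f^{ij}g_{ij}\leq C$. For
$x\in\operatorname{int}P$, the supremum
$g^*(x)=\sup_\xi(x\cdot\xi-g(\xi))$ is attained, and every maximizer is
a subgradient of the convex function $g^*$ at $x$. By Lemma
\ref{lem:contact}(i) and Proposition \ref{prop:decay},
\[
|\{x\in P\mid|\nabla g^*|\geq t\}|\leq C\mu\{|\xi|\geq t\}\leq Ce^{-t/C}.
\]
Lemma \ref{lem:tails} now bounds the oscillation of $g^*$. By Lemma
\ref{lem:contact}(ii), some $x\in B_{1/\Lambda}$ has a maximizer in
$B_R$, where $g\geq-C$. So $g^*\leq C$ at this point, and hence on all of
$\operatorname{int}P$. This means that $g\geq h-C$, and (i) follows
because $f\leq h$.

(ii) Now $Kh-\kappa-p\cdot\xi\geq\varepsilon|\xi|$. With
$\langle\xi\rangle=(1+|\xi|^2)^{1/2}$, the function
\[
g=G+Kf-p\cdot\xi-\tfrac\varepsilon2\langle\xi\rangle
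\]
therefore attains its minimum. At that point
$\frac\varepsilon2f^{ij}\langle\xi\rangle_{ij}\leq Kn+\Lambda$. Since
$\det D^2\langle\xi\rangle=\langle\xi\rangle^{-n-2}$, we get
$G\geq-(n+2)\log\langle\xi\rangle-C$ there. Moreover
$Kf-p\cdot\xi\geq\varepsilon|\xi|-C$, by Proposition \ref{prop:decay}. So
$\min g\geq-C$, which proves (ii).

For the last assertion take $p=0$, $\varepsilon=1$ and
$K=\Lambda(\Lambda+1)$.
\end{proof}

\subsection{Estimates near a simple point} \hfill

The integral estimates in this subsection are adaptations of those of
Chen and Cheng \cite{CC}. We localize them by means of an exhausting
weight, in the spirit of Tsuji \cite{Ts}, so that they are unaffected
when distant faces of $P$ degenerate. For a K\"ahler metric
$g_{j\bar k}$ we write
$\Delta=g^{j\bar k}\partial_j\bar\partial_k$ and
$\langle\nabla a,\nabla b\rangle=\operatorname{Re}g^{j\bar k}a_jb_{\bar k}$.
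A subscript $\psi$ refers to the metric $\ddb\psi$.

\begin{lemma}\label{lem:Moser}
Let $\psi$ be smooth and strictly plurisubharmonic on $B_2\subset\C^n$.
Put $E=\log\det(\psi_{j\bar k})$ and $T=\sum\psi_{j\bar j}$. Then
$T+|\nabla E|$ is bounded on $B_{1/2}$ in terms of $n$, $\sup|E|$,
$\sup|\Delta_\psi E|$ and $\|T\|_{L^{p_0}(B_2)}$, for some $p_0=p_0(n)$.
\end{lemma}

\begin{proof}
Let $W=e^{E/2}|\nabla E|_\psi^2$. We apply Bochner's formula in a unitary
frame, with covariant derivatives. Since the Ricci tensor is
$-E_{j\bar k}$, its contribution cancels against part of the term
$\langle\nabla E,\nabla|\nabla E|^2\rangle$ from the product rule. What
remains is
\[
e^{-E/2}\Delta_\psi W=|E_{jk}+\tfrac12E_jE_k|^2+|E_{j\bar k}|^2
+2\langle\nabla\Delta_\psi E,\nabla E\rangle_\psi
+\tfrac12(\Delta_\psi E)|\nabla E|^2_\psi .
\]
Differentiating the definition of $E$ twice gives
$\Delta_\psi T\geq\sum\partial_j\bar\partial_jE\geq-T|\partial\bar\partial E|_\psi$.
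Also $T\geq c>0$. Hence $Q=W+T$ satisfies
\[
\Delta_\psi Q\geq2e^{E/2}\langle\nabla\Delta_\psi E,\nabla E\rangle_\psi-CTQ .
\]
Multiply by $\eta^2Q^{p-1}e^E$, where $p\geq2$ and $\eta\geq0$ is a
cutoff function. Integrate by parts on both sides, removing the
derivative from $\Delta_\psi E$. As $c\leq Q$ and $W\leq Q$, we obtain
\begin{align*}
(p-1)\int\eta^2Q^{p-2}|\nabla Q|_\psi^2
\leq{}&C\int\big(\eta|\nabla\eta|_\psi+(p-1)\eta^2\big)Q^{p-1}|\nabla Q|_\psi\\
&+C\int\big(T\eta^2+\eta|\nabla\eta|_\psi\big)Q^p .
\end{align*}
By Cauchy--Schwarz and $|\nabla\eta|_\psi^2\leq CT^{n-1}|\nabla\eta|^2$,
\[
\int|\nabla(\eta Q^{p/2})|^2_\psi\leq
Cp^2\|\eta\|_{C^1}^2\int_{\operatorname{supp}\eta}T^nQ^p .
\]
Choose $r<2$ and $q$ with $2<q<r^*=2nr/(2n-r)$. We have
$|\nabla\cdot|^2\leq T|\nabla\cdot|^2_\psi$. H\"older's inequality on both
sides, followed by Sobolev's inequality, gives
\[
\|\eta Q^{p/2}\|_{L^{r^*}}\leq
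Cp\,\|\eta\|_{C^1}\|Q^{p/2}\|_{L^q(\operatorname{supp}\eta)} .
\]
Moser iteration and the usual lowering of the exponent
\cite[Chapter 4]{HL} yield $\sup_{B_{1/2}}Q\leq C\|Q\|_{L^1(B_1)}$.
Finally, integrating $\eta^2Ee^E\Delta_\psi E$ by parts gives
$\int\eta^2|\nabla E|^2_\psi\leq C\int(\eta^2+|\nabla\eta|^2_\psi)\leq C$.
So $Q$ is bounded, and $|\nabla E|^2\leq CTW$.
\end{proof}

Fix $y\in P$ and coordinates adapted to $y$. We call a constant
\term{controlled} if it depends only on $n$, $\Lambda$, the linear change
of coordinates, a positive lower bound for the numbers $\ell_b(y)$ with
$b>m$, and bounds for the derivatives of $A$. The constants in
\eqref{eq:box} are controlled.

\begin{proposition}\label{prop:higher}
On each compact subset of $U_y$, the function $\psi=\psi_y$ has
controlled $C^k$ bounds for all $k$, and $\ddb\psi$ has a controlled
positive lower bound.
\end{proposition}

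\begin{proof}
After a controlled change of $\Lambda$, \eqref{eq:Lambda} holds in the
adapted coordinates. In them $\bn_a=-e_a$ and $s_a=1$ for $a\leq m$. Put
\[
E=G-\sum_{a\leq m}\xi_a,\qquad
\psi_0=\sum_{a\leq m}\log(1+e^{\xi_a})
+\sum_{j>m}\log(e^{\xi_j/2}+e^{-\xi_j/2}).
\]
Then $E$ is the logarithm of the determinant of $\ddb\psi$ in the
coordinates $\zeta_a$ ($a\leq m$), $\log\zeta_j$ ($j>m$). It is smooth on
$U_y$, and $\Delta_\psi E=-A$. The form $\ddb\psi_0$ is the restriction
of the product Fubini--Study metric of $(\mathbb{CP}^1)^n$, to which a
subscript $0$ will refer, and $0\leq\psi_0\leq\rho+C$. The volume forms
satisfy $d\mu_\psi=e^Fd\mu_0$ with $F=E+2\psi_0$. The total mass of
$\mu_\psi$ is a dimensional multiple of $|P|$. Let $T=\Delta_0\psi$ and
$S=\Delta_\psi\psi_0$. Then
\begin{equation}\label{eq:traces}
S\geq ne^{-F/n},\qquad ST\geq n^2,\qquad T\leq e^FS^{n-1}.
\end{equation}

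\textit{Step 1: $|F|\leq C(1+\rho)$.} We have $h_y(\bn_a)=0$ for
$a\leq m$, and $h_y(\bn_b)\geq c$ for $b>m$. Checking on the rays of the
fan, we find a controlled $K$ with
\[
\Big|\kappa+\sum_{a\leq m}\xi_a\Big|\leq Kh_y .
\]
So Proposition \ref{prop:twosided}(i) applies with
$p=Ky-(e_1+\dots+e_m)$, and gives $E\leq Kh_y+C$.

The same inequality shows that $E+Kh_y$ is bounded below. Recall that
$|\psi-h_y|\leq C$. Thus, for a large controlled $K'$, the function
$E+K'\psi-\psi_0$ attains a minimum on $U_y$, and $K'\psi-3\psi_0\geq-C$.
At the minimum $S\leq K'n+\Lambda$, so $F\geq-C$ there. The minimum value
is that of $F+K'\psi-3\psi_0$, hence at least $-C$. This proves the lower
bound.

\textit{Step 2: $Te^{-N\rho}$ is bounded for some controlled $N$.} The
bound itself may depend on $u$. We have
$T=\sum_ju^{jj}(1+\tau_j)^2/\tau_j$. The $u^{jj}$ are bounded, and
$u^{aa}=O(\ell_a)$ for $a\leq m$. Finally
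\[
\log(\ell_a/\tau_a)=-\sum_{b>m}\nu_{b,a}\log\ell_b+O(1)\leq C\rho+O(1)
\]
by \eqref{eq:proper}, with $C$ controlled.

\textit{Step 3: $T$ has controlled bounds in $L^p_{\rm loc}$ for all
$p\geq2$.} Put $\Phi=K\psi-3\psi_0$, with a new controlled $K$ so large
that
\begin{equation}\label{eq:weight}
F+\Phi\geq|F|+N\rho-C .
\end{equation}
Then $\Delta_\psi(F+\Phi)\leq C-S$ and $\Delta_0\Phi\leq KT$. The
Aubin--Yau inequality \cite[Chapter 3]{Sz} and \eqref{eq:traces} give
\[
\Delta_\psi\log T\geq T^{-1}\Delta_0F-BS,\qquad B=B(n).
\]
Take $\gamma=p+B+1$, and set
\[
V=e^{-\gamma(F+\Phi)}T,\qquad H=(\gamma-1)F+\gamma\Phi .
\]
By Step 2, $V$ is bounded. With constants now depending on $p$,
\begin{equation}\label{eq:logV}
\Delta_\psi\log V\geq\frac{\Delta_0H}{(\gamma-1)T}+S-C .
\end{equation}

Let $\eta$ be a Lipschitz function with compact support, and put
\[
I_1=\int\eta^2V^p|\nabla\log V|^2_\psi\,d\mu_\psi,\qquad
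I_2=\int V^p|\nabla\eta|^2_\psi\,d\mu_\psi .
\]
Integrate \eqref{eq:logV} against $\eta^2V^pd\mu_\psi$. The left side
gives at most $-(p-1)I_1+I_2$. On the right,
$T^{-1}V^pd\mu_\psi=V^{p-1}e^{-H}d\mu_0$. Integrating by parts and
completing the square in $\eta\nabla H$, we get
\begin{align*}
\int\eta^2V^{p-1}e^{-H}\Delta_0H\,d\mu_0
&\geq-\frac14\int V^{p-1}e^{-H}
\big|(p-1)\eta\nabla\log V+2\nabla\eta\big|_0^2\,d\mu_0\\
&\geq-\tfrac12(p-1)^2I_1-2I_2,
\end{align*}
because $|\nabla\cdot|_0^2\leq T|\nabla\cdot|^2_\psi$. Since
$\gamma-1\geq p-1\geq1$, it follows that
\[
\int\eta^2V^pS\,d\mu_\psi\leq C_1\int\eta^2V^p\,d\mu_\psi+3I_2 .
\]

Take $\eta=\min(1,(2-\psi/R)^+)$. As $\Delta_\psi\psi=n$,
\[
\int|\nabla\eta|^2_\psi\,d\mu_\psi
\leq R^{-2}\int_{\{\psi<2R\}}|\nabla\psi|^2_\psi\,d\mu_\psi
=nR^{-2}\int(2R-\psi)^+d\mu_\psi=O(1/R).
\]
Since $V$ is bounded, $I_2\to0$ as $R\to\infty$. Hence
$\int V^pS\,d\mu_\psi\leq C_1\int V^pd\mu_\psi<\infty$, and so
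\[
\int V^p\,d\mu_\psi\leq2\int_{\{S\leq2C_1\}}V^p\,d\mu_\psi .
\]
On $\{S\leq2C_1\}$ we have $V\leq C$, by \eqref{eq:traces} and
\eqref{eq:weight}. Together with Step 1, this completes Step 3.

\textit{Step 4.} By Lemma \ref{lem:Moser}, on compact sets $\ddb\psi$ is
uniformly equivalent to the flat metric and $E$ is uniformly Lipschitz.
A theorem of Y.~Wang \cite{Wa} states that bounds on a plurisubharmonic
function and on its Laplacian, together with a positive lower bound and
a H\"older bound on its Monge--Amp\`ere density, imply an interior
$C^{2,\alpha}$ bound. Higher derivatives are then bounded by applying
Schauder estimates alternately to $\Delta_\psi E=-A(x)$, where
$x_j=y_j+\zeta_j\partial\psi/\partial\zeta_j$, and to the derivatives of
$\log\det(\psi_{j\bar k})=E$.
\end{proof}

\section{From slices to convex bodies}\label{sec:proofs}

\subsection{Transversal slices} \hfill

\begin{proposition}\label{prop:simple}
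If $P$ is a simple labelled polytope, $A\in C^\infty(P)$, and the datum
is stable, then $\Ab(u)=A$ is solvable in $\cS(P)$.
\end{proposition}

\begin{proof}
Let $A_t=(1-t)\Ab(u_0)+tA$. The datum at $t=0$ is stable by Propositions
\ref{prop:classical} and \ref{prop:necessity}. The set of $t\in[0,1]$ for
which the equation is solvable in $\cS(P)$ contains $0$, and it is open
by Proposition \ref{prop:open}.

The inequality of Proposition \ref{prop:uniform} holds at $t=0$ and
$t=1$, and hence for all $t\in[0,1]$ with the same $\lambda$. Normalized
solutions therefore satisfy $\int u_t\,d\sigma\leq n|P|/\lambda$, so
\eqref{eq:Lambda} holds uniformly. Let solvable parameters $t_k$ converge
to $t$. Along a subsequence $f_{t_k}$ converges locally uniformly to some
$f$, and $f-h$ is bounded by Proposition \ref{prop:decay}. By Proposition
\ref{prop:higher}, the potentials converge smoothly on every $U_y$, and
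the limit is strictly plurisubharmonic. Proposition
\ref{prop:dictionary}(ii) gives a solution in $\cS(P)$ at $t$. So the set
is also closed.
\end{proof}

\begin{proposition}\label{prop:dense}
Every stable datum is a limit of stable data $(P_k,\sigma_k,A_k)$, where
$P_k$ is a simple labelled polytope and $A_k\in C^\infty(P_k)$.
\end{proposition}

\begin{proof}
Surface measure on the boundary of a convex body is weakly continuous
under Hausdorff convergence \cite[Section 4.2]{Schn}. The density $s$ is
an $L^1$ limit of restrictions of continuous functions on $\R^n$ with the
same bounds, and $\overline\Omega$ is a limit of strictly convex bodies.
By a diagonal argument, it suffices to approximate $(\Omega,\sigma)$ when
$s$ is continuous on $\R^n$ and $\Omega$ is strictly convex.

Take polytopes $P_k\to\overline\Omega$, and make them simple by small
generic translations of their facets. The diameters of the facets tend
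to zero, since $\partial\Omega$ contains no segment. Choose a point $y_a$
in each facet and label the facet so that $s_a=s(y_a)$. Then
$\sigma_k\to\sigma$.

Returning to the original datum, mollify $A1_\Omega$ at scale $1/k$, and
add the affine function which makes $\cL_k$ vanish on affine functions.
This correction tends to zero because $\cL$ vanishes on affine functions.
The resulting data converge, and they are stable for large $k$ by
Proposition \ref{prop:uniform}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}} \hfill
\label{sub:limit}

Each of (ii) and (iii) implies the hypothesis of Proposition
\ref{prop:necessity} with $H^{ij}=u^{ij}$, and hence (i). For (iii), divide
$\cF(u+t\phi)-\cF(u)\geq0$ by $t$ and apply Fatou's lemma as
$t\downarrow0$.

Assume (i). Take any sequence as in Proposition \ref{prop:dense}, and let
$u_k\in\cS(P_k)$ be the normalized solutions given by Proposition
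\ref{prop:simple}. Since $\cL_k(u_k)=n|P_k|$, Proposition
\ref{prop:uniform} shows that \eqref{eq:Lambda} holds with one $\Lambda$
for all large $k$. By Propositions \ref{prop:decay} and
\ref{prop:twosided},
\begin{equation}\label{eq:summary}
h_k-C\leq f_k\leq h_k,\qquad -C(1+|\xi|)\leq G_k\leq C-c|\xi|,
\end{equation}
and the $u_k$ have a common modulus of continuity.

\textit{Interior convergence.} We argue as in \cite{CHLS}, using two known
estimates. Let $f$ be a smooth convex function which is constant on the
boundary of a convex domain $Z$, where $B_r\subset Z\subset B_R$, and let
$\det D^2f$ lie between two positive constants on $Z$. First, bounds on
$|g|$ and $|f^{ij}g_{ij}|$ give an interior H\"older bound on $g$
(Caffarelli--Guti\'errez \cite{CG}; see \cite{Le} for the inhomogeneous
form). Second, a H\"older bound on $\det D^2f$ gives an interior
$C^{2,\alpha}$ bound on $f$ (Caffarelli \cite{Ca}).

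By \eqref{eq:summary} and \eqref{eq:forms}, these apply uniformly in $k$
to $Z=\{f_k<t\}$ and $g=G_k$, for every $t>0$. So a subsequence of $f_k$
converges in $C^2_{\rm loc}(\R^n)$ to a function $f$ with $D^2f>0$ which
satisfies \eqref{eq:summary}, with $h$ the support function of $\Omega$.
Linear elliptic theory bounds $G_k$ in $W^{2,p}_{\rm loc}$ for all $p$.
Hence $f\in C^{3,\alpha}_{\rm loc}$, and $f^{ij}G_{ij}=-A(\nabla f)$ almost
everywhere. Bootstrapping gives smoothness where $A$ is smooth.

Since $f-h$ is bounded, $\nabla f$ is a diffeomorphism from $\R^n$ onto
$\Omega$. Let $u$ be the Legendre transform of $f$. Then $u_k\to u$ in
$C^2_{\rm loc}(\Omega)$, and $u$ inherits the modulus of continuity and
the estimates of Lemmas \ref{lem:barrier} and \ref{lem:tails}. This gives
the upper bound in \eqref{eq:gradient}. The lower bound follows from
\[
e^{-C(1+|\nabla u|)}\leq w\leq C\delta^{1/2}.
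\]

\textit{The boundary condition.} For $\phi\in C^\infty(\R^n)$, a change of
variables in \eqref{eq:weak} gives
\begin{equation}\label{eq:dualweak}
\sum_{i,j}\int_{\R^n}(f_k)_{ij}\,\phi_{ij}(\nabla f_k)\,e^{G_k}d\xi
=\cL_k(\phi).
\end{equation}
As $|\nabla f_k|\leq\Lambda$, the divergence theorem gives
$\int_{B_R}\operatorname{tr}D^2f_k\leq CR^{n-1}$. By \eqref{eq:summary},
\[
\int_{\{|\xi|\geq R\}}\operatorname{tr}(D^2f_k)\,e^{G_k}d\xi
\leq C\sum_{j\geq R}j^{n-1}e^{-cj},
\]
which tends to zero as $R\to\infty$, uniformly in $k$. Thus
$u^{ij}\in L^1(\Omega)$, and we may pass to the limit in
\eqref{eq:dualweak}. This is \eqref{eq:weak} for smooth $\phi$. The
common modulus of continuity gives
$\cL(u)=\lim\cL_k(u_k)=n|\Omega|$. So (ii) holds.

\textit{Minimality and uniqueness.} By \eqref{eq:summary},
$\int_\Omega|\log\det D^2u|\,dx=\int|G|e^Gd\xi$ is finite. For $v\in\cC$
we have, almost everywhere,
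\[
\log\det D^2v-\log\det D^2u\leq u^{ij}v_{ij}-n .
\]
Integrating, and using \eqref{eq:Fatou} and $\cL(u)=n|\Omega|$, we get
$\cF(v)\geq\cF(u)$. This proves (iii). Equality forces $D^2v=D^2u$ almost
everywhere and the singular part of the Hessian measure of $v$ to
vanish, so that $v-u$ is affine.

Finally, if $v$ is another solution, two applications of
\eqref{eq:Fatou} give
\[
\int_\Omega(u^{ij}v_{ij}+v^{ij}u_{ij})\,dx\leq\cL(v)+\cL(u)=2n|\Omega|.
\]
The integrand is at least $2n$, with equality only where $D^2u=D^2v$.
Hence $v-u$ is affine. \hfill $\square$

\subsection{Non-transversal slices and toric varieties} \hfill

By uniqueness, we are free to choose the approximating sequence in
Subsection \ref{sub:limit}.

\begin{proof}[Proof of Theorem \ref{thm:polytope}]
Translate the slicing subspace $\ell(\R^n)\subset\R^d$ by generic vectors
$\varepsilon^{(k)}\to0$. The new slices are transversal, so the labelled
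polytopes $P_k=\{\ell_a+\varepsilon_a^{(k)}\geq0\text{ for all }a\}$ are
simple. They have the same $\nu_a$ as $P$. Extend $A$ smoothly, and
correct it by affine functions as in Proposition \ref{prop:dense}. We
obtain convergent data, stable for large $k$, with $A_k\to A$ smoothly.

Let $y\in P$ be simple. Choose $y_k\to y$ on the facets $1,\dots,m$ of
$P_k$. The other defining functions stay bounded below at $y_k$, and the
same linear coordinates are adapted to every $y_k$. So Proposition
\ref{prop:higher} applies to $f_k-y_k\cdot\xi$ uniformly in $k$. Hence
$f-y\cdot\xi$ extends to a smooth strictly plurisubharmonic function on
$U_y$, and Proposition \ref{prop:dictionary}(ii) concludes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:toric}]
Since $f$ is convex and $f-h$ is bounded, $f$ defines a bounded
semipositive invariant metric on $L$. The regular locus of $X$ is covered
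by the affine charts of the unimodular cones of the fan. For integral
adapted coordinates these charts are among the $U_y$, and $\psi_y$ is a
local potential of the curvature. By the preceding proof, the curvature is
a smooth K\"ahler form there. Its scalar curvature is the affine function
$A$ of the momentum map, so it is extremal.
\end{proof}

\subsection{Strictly convex domains} \hfill

\begin{proof}[Proof of Theorem \ref{thm:curved}]
Extend $s$ continuously, and use the polytopes with $s_a=s(y_a)$ from the
proof of Proposition \ref{prop:dense}. Fix $y\in\partial\Omega$ and
$\varepsilon>0$, and put $e=\bn(y)$. The function $(y'-y)\cdot\bn(y')$ is
continuous on $\partial\Omega$ and positive for $y'\neq y$. So for large
$K$ the vectors
\[
p_+=Ky+(s(y)-2\varepsilon)e,\qquad p_-=Ky-(s(y)+3\varepsilon)e
\]
satisfy, for every $y'\in\partial\Omega$ and $\bn'=\bn(y')$,
\[
p_+\cdot\bn'\leq Kh(\bn')+s(y')-\varepsilon,\qquad
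p_-\cdot\bn'\leq Kh(\bn')-s(y')-2\varepsilon .
\]
As $k\to\infty$, every limit of pairs $(y_a,\bn_a)$ has the form
$(y',\bn(y'))$. Hence for large $k$ the vectors $p_+$ and $p_-$ satisfy
on $P_k$ the hypotheses of parts (i) and (ii) of Proposition
\ref{prop:twosided}, respectively. In the limit,
\begin{equation}\label{eq:Gasymptotic}
|G(\xi)+s(y)\,e\cdot\xi|\leq3\varepsilon|\xi|+K(h(\xi)-y\cdot\xi)+C .
\end{equation}

Let $x\to y$ and $\xi=\nabla u(x)$. Then $|\xi|\to\infty$. Since
$h(\xi)-x\cdot\xi=h(\xi)-f(\xi)-u(x)$ is bounded, we have
$h(\xi)-y\cdot\xi=o(|\xi|)$. As $\Omega$ has only one supporting
hyperplane at $y$, it follows that $\xi/|\xi|\to e$. Now
\eqref{eq:Gasymptotic} gives \eqref{eq:ratio}.

Put $x_t=(1-t)y$ and $q(t)=s(y)\,y\cdot\nabla u(x_t)/(y\cdot e)$. By
convexity $q$ is nonincreasing. As $t\downarrow0$ we have
$q(t)\sim\log\det D^2u(x_t)$ by \eqref{eq:ratio}, and
$\delta(x_t)\sim(y\cdot e)t$. Lemma \ref{lem:barrier} therefore gives
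\[
\liminf_{t\downarrow0}\,q(t)/\log(1/t)\geq1 .
\]
On the other hand, \eqref{eq:summary} shows that for every $\beta<1$
\[
\int_\Omega(\det D^2u)^\beta dx=\int_{\R^n}e^{(1-\beta)G}d\xi<\infty .
\]
By Fubini's theorem, for almost every $y$ we get
$\int_0^{1/2}e^{\beta q(t)}dt<\infty$ for all $0<\beta<1$. By monotonicity
$te^{\beta q(t)}$ is then bounded. Thus $q(t)\sim\log(1/t)$, and
\eqref{eq:dlogd} follows by integrating
$\frac{d}{dt}u(x_t)=-(y\cdot e)q(t)/s(y)$.
\end{proof}

\section{Final remarks}\label{sec:remarks}

\begin{remark}{\rm
For smooth domains, Donaldson \cite[Definition 2]{Do05} suggested a class
of functions defined by bounds on the remainder in \eqref{eq:dlogd} and on
some of its derivatives up to third order. He noted that the definition
might have to be changed in an existence theory. We have worked with the
variational boundary condition \eqref{eq:weak}, and we have not proved
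those finer bounds. By Theorem \ref{thm:main}, a solution in his class
must coincide with ours, so what remains is a question of boundary
regularity for a single function. Likewise, we do not determine the
asymptotics at the non-simple faces of a polytope beyond
\eqref{eq:gradient}.
}\end{remark}

\begin{remark}{\rm
Abreu's equation on smooth convex domains has also been studied with
prescribed boundary values of $u$; see for instance \cite{CLS10}. That is
a different problem. Here the boundary values are unknown, and $\sigma$
is prescribed instead.
}\end{remark}

\begin{remark}{\rm
Proposition \ref{prop:necessity} and Theorem \ref{thm:main} give a linear
criterion for existence. If some continuous, integrable, positive definite
matrix field satisfies $\int H^{ij}\phi_{ij}=\cL(\phi)$ for all smooth
$\phi$, then so does the inverse Hessian of a convex function. For simple
polytopes, compare Legendre's result on extremal almost K\"ahler metrics
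\cite{Leg}.
}\end{remark}

\begin{remark}{\rm
Transverse K\"ahler structures on manifolds such as $M$ appear in the work
of Meersseman \cite{Me}, and the general theory of transversely elliptic
operators is due to El Kacimi-Alaoui \cite{EK}. Openness for non-rational
labels can also be proved directly in the vertex charts, as Donaldson
\cite{Do08} does; see the discussion in \cite{Leg}.
}\end{remark}

\begin{remark}{\rm
The lower bound on $s$ is what produces the exponential decay in
Proposition \ref{prop:decay}. If $\sigma$ vanishes on part of the
boundary, one expects complete ends, as for metrics of Poincar\'e type,
and only polynomial decay. Our theorems do not cover that case.
}\end{remark}

\end{document}
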